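\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\nabla}
\newcommand{\m}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\hR}{\hat R}

\title[Finite-time singularities of the HCF]{Finite-time singularities of the Hermitian curvature flow on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

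\begin{document}

\begin{abstract}
We prove that the Hermitian curvature flow (HCF) of Streets and Tian develops finite-time singularities on every compact complex manifold of dimension at least $12$, including complex tori and manifolds with ample canonical bundle. The singularity forms at one prescribed point, it is of Type II, and it is modelled on an explicit complete non-K\"ahler static metric on $\C^n$. The initial metrics leading to such singularities are dense in $W^{2,2}$. We obtain singularities of the same kind for Ustinovskiy's positive HCF in large even dimension, and for an open dense set of flows of the Streets--Tian family in large dimension.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{Hermitian curvature flow} (HCF) was proposed by Streets and Tian \cite{ST} as an extension of the K\"ahler--Ricci flow to arbitrary Hermitian metrics. Their original motivation was to deform Hermitian metrics towards K\"ahler ones. They proved that this happens for initial data which are $C^\infty$-close to a K\"ahler--Einstein metric with $c_1(M)<0$ or $c_1(M)=0$.

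\medskip
Let $(M,g)$ be a Hermitian manifold of complex dimension $n$, and let $\Omega$ and $T$ be the curvature and the torsion of its Chern connection $\N$. In a unitary frame, summing over repeated indices, set $S_{i\bar j}=\Omega_{k\bar ki\bar j}$, $w_i=T_{ik}^k$ and
$$
Q^1_{i\bar j}=T_{ik}^l\overline{T_{jk}^l}\,,\quad Q^2_{i\bar j}=\overline{T_{kl}^i}T_{kl}^j\,,\quad Q^3_{i\bar j}=w_i\bar w_j\,,\quad Q^4_{i\bar j}=\tfrac12\big(\bar w_kT_{ki}^j+w_k\overline{T_{kj}^i}\big)\,.
$$
Each $(c_1,c_2,c_3,c_4)\in\R^4$ defines a strictly parabolic flow
\begin{equation}\label{HCF}
\partial_tg_t=-K(g_t)\,,\qquad K:=S-Q\,,\qquad Q:=\sum c_iQ^i\,.
\end{equation}
The HCF corresponds to $(\frac12,-\frac14,-\frac12,1)$. The choice $(0,-\frac12,0,0)$ gives Ustinovskiy's \emph{positive} HCF \cite{U1}. The choice $(1,0,0,0)$, restricted to pluriclosed metrics, gives the pluriclosed flow.

\medskip
Far from K\"ahler metrics, the HCF has mostly been studied under a homogeneity assumption. Lafuente, Pujia and Vezzoni \cite{LPV} showed that left-invariant solutions on complex unimodular Lie groups are immortal and approach expanding solitons. Pujia \cite{P} described the structure of these solitons. On a compact quotient of such a group, or on a manifold with $c_1(M)<0$, the basic question is then whether \emph{every} solution is immortal. For the Chern--Ricci flow the answer is yes \cite{G,TW}. For the pluriclosed flow, Streets \cite{S} recently proved global existence and convergence on K\"ahler manifolds with $c_1(M)<0$ or $c_1(M)=0$.

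\medskip
Our main result is that, for most of the flows \eqref{HCF} and in high dimension, no assumption on the complex manifold can guarantee long-time existence.

\begin{theorem}\label{main}
Assume that one of the following holds:
\begin{itemize}
\item[\rm (a)] $c_3\neq0$;
\item[\rm (b)] $c_3=c_4=0$ and $c_1\notin[0,1]$;
\item[\rm (c)] $c_3=0$ and $c_2\notin[-\frac14,0]$.
\end{itemize}
Then there is $n_0$ such that for every $n\geq n_0$, with $n$ even in case {\rm (c)}, there exist $\nu>0$ and a complete non-K\"ahler metric $g_B$ on $\C^n$, with $K(g_B)=0$, having the following property.

Let $(M,\hat g)$ be a compact Hermitian manifold of dimension $n$, let $p\in M$ and $\epsilon>0$, and let $k>\nu$ be an integer. Then \eqref{HCF} has a smooth solution $g_t$ on $M$, with $t\in[0,t_*)$ and $0<t_*<\epsilon$, such that
\begin{itemize}
\item[\rm (i)] $g_0=\hat g$ outside the ball of radius $\epsilon$ about $p$, and $\|g_0-\hat g\|_{W^{2,2}}<\epsilon$;
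\item[\rm (ii)] as $t\to t_*$, $g_t$ converges in $C^\infty_{\rm loc}(M\setminus\{p\})$ to a Hermitian metric;
\item[\rm (iii)] $C^{-1}\leq(t_*-t)^{k/\nu}\sup_M\big(|\Omega|+|T|^2\big)\leq C$ for some $C>0$;
\item[\rm (iv)] after pull-back by dilations of a holomorphic chart centred at $p$, the metrics $(t_*-t)^{-k/\nu}g_t$ converge to $g_B$ in $C^\infty_{\rm loc}(\C^n)$.
\end{itemize}
\end{theorem}

Since $k/\nu>1$, these singularities are of Type II. The HCF falls under (a) and the positive HCF under (c). For the former we can make everything explicit.

\begin{theorem}\label{mainST}
For the HCF, Theorem \ref{main} holds with $n_0=12$, with $\nu=(n-2)/n$, and with the ${\rm U}(n)$-invariant metric $g_B$ given by \eqref{x} and \eqref{gB} below. In particular, all the blow-up rates $(t_*-t)^{-kn/(n-2)}$, $k=1,2,\dots$, occur.
\end{theorem}

\begin{cor}\label{cor}
On every compact complex manifold of dimension at least $12$, the Hermitian metrics whose HCF becomes singular in finite time are $W^{2,2}$-dense among smooth Hermitian metrics. This applies to complex tori, to all compact quotients of complex Lie groups, and to manifolds with $c_1(M)<0$. The same holds for the positive HCF in every sufficiently large even dimension.
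\end{cor}

Thus left-invariance cannot be removed from the long-time existence theorem of \cite{LPV}, and closeness cannot be removed from the stability theorem of \cite{ST}. We do not claim that $12$ is optimal: the metric $g_B$ of Theorem \ref{mainST} exists for all $n\geq3$, and the restriction comes from a pointwise stability estimate. Our results say nothing about $Q=0$ or $Q=Q^1$.

\medskip
The proof starts from the observation that the equation $K=0$ has a non-K\"ahler cone solution on $\C^n\setminus\{0\}$, which is smoothed out by a static metric $g_B$ on $\C^n$ itself. Since no exceptional divisor is involved, $g_B$ can be inserted in any coordinate ball. We construct a solution along which the inserted copy shrinks to the cone in finite time.

\medskip
Finite-time singularities were previously found by Pediconi and Pujia for the HCF on Hopf surfaces \cite{PP}, and by Ustinovskiy for the positive HCF on homogeneous manifolds \cite{U2}. There are also the singularities of the K\"ahler--Ricci flow. As far as we know, no singular solution of either flow was known on a K\"ahler manifold with nef canonical bundle. The mechanism of a stationary solution shrinking to a stable cone goes back to Herrero and Vel\'azquez; see \cite{V} for the mean curvature flow and \cite{Sto1} for the Ricci flow with symmetries. Our gluing argument is related to those of \cite{BK,DO}. The idea of placing a singularity in a closed manifold by adjusting finitely many unstable modes appears in \cite{Sto2}.

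\medskip
In Section 2 we linearize $K$, compute it on symmetric metrics and define stable static metrics. In Section 3 we show that every stable static metric models a singularity on every compact complex manifold of the same dimension. In Section 4 we construct such metrics and deduce the results above.

\bigskip
\noindent{\bf Notation and conventions.} We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $m=n-1$. Hermitian forms $h$ are identified with Hermitian endomorphisms of $T^{1,0}M$, and $\N h$ is the $(1,0)$-part of the covariant derivative. Squared norms are sums of squared moduli of components in a unitary frame. The letters $c,C$ denote positive constants which may change from line to line.

\section{Results on the HCF tensor}

\subsection{The linearized operator}
Let $\cL_gh:=-\frac d{d\lambda}\big|_{0}K(g+\lambda h)$. In the direction $h$, the Chern connection varies by $\N h$. Hence the endomorphism $\Omega_{i\bar j}$ varies by $-\N_{\bar j}\N_ih$, and $T$ and $w$ vary by
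\begin{equation}\label{varT}
\mathcal T(X,Y)=(\N_Xh)Y-(\N_Yh)X\,,\qquad \mathcal W(X)=\tr\mathcal T(X,\cdot)\,.
\end{equation}
It follows that
\begin{equation}\label{lin}
\la\cL_gh,h\ra=\tfrac12\Delta|h|^2-|\N h|^2+\re\la\N h,B(h)\ra+V(h)\,.
\end{equation}
Here $\re\la\N h,B(h)\ra$ is the derivative of $\la Q,h\ra$ when $T$ varies by $\mathcal T$ and $g$ is fixed. In a unitary frame in which $h$ is diagonal, with eigenvalues $h_i$,
\begin{equation}\label{V}
V(h)=\sum h_ih_j\Omega_{i\bar ij\bar j}-\sum h_i^2K_{i\bar i}+V_Q(h)\,,
\end{equation}
where $V_Q(h)$ is the derivative of $\sum h_iQ_{i\bar i}$ when each $T_{ij}^k$ is replaced by $e^{\lambda(h_k-h_i-h_j)/2}T_{ij}^k$.

\begin{lemma}\label{bounds}
Suppose $K(g)=0$. Let $\|\Omega\|$ and $\|Q^1\|$ be the suprema of $|\Omega(X,\bar X,Y,\bar Y)|$ and $Q^1(X,\bar X)$ over unit vectors at a point. Then, for $|h|=1$,
$$
|B(h)|^2+|V(h)|\leq C\big(n\|\Omega\|+|T|^2\big)+Cn\big(|w|^2+\|Q^1\|\big)\,,
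$$
where $C$ depends only on the $c_i$. The last term can be omitted if $c_3=c_4=0$.
\end{lemma}

\begin{proof}
We have $|\mathcal T|\leq2|\N h|$ and $|\mathcal W|\leq\sqrt n\,|\mathcal T|$. The variations of $\la Q^1,h\ra$ and $\la Q^2,h\ra$ are at most $2|T||\mathcal T|$, and that of $\la Q^3,h\ra$ is at most $2|w||\mathcal W|$. Since $\la Q^4,h\ra=\re\sum\bar w_k\tr\big(hT(e_k,\cdot)\big)$, its variation is at most $|w||\mathcal T|+\|Q^1\|^{1/2}|\mathcal W|$. This bounds $B$. Next, $(\sum|h_i|)^2\leq n$ bounds the first term of \eqref{V}. Finally, $Q^1,Q^2$ contribute at most $C|T|^2$ to $V_Q$, and $Q^3,Q^4$ at most $C(|w|^2+|w||T|)$.
\end{proof}

For a positive function $\Phi$ we set
\begin{equation}\label{defm}
\m(g,\Phi):=\frac{\Delta\Phi}\Phi+\max_{|h|=1}\Big\{\re\la\partial\log\Phi\otimes h,B(h)\ra+\tfrac14|B(h)^\perp|^2+V(h)\Big\}\,,
\end{equation}
where $\perp$ denotes the component orthogonal to $\Lambda^{1,0}\otimes h$. This quantity depends continuously on the $2$-jets of $g$ and $\log\Phi$, and $\m(\lambda g,\Phi)=\lambda^{-1}\m(g,\Phi)$.

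\begin{lemma}\label{kato}
Wherever $h\neq0$, the function $u=|h|/\Phi$ satisfies
$$
\frac{\la\cL_gh,h\ra}{\Phi|h|}\leq\Delta u+C\big(|T|+|\partial\log\Phi|\big)|\partial u|+\m(g,\Phi)\,u\,,
$$
with $C$ depending only on $n$ and the $c_i$.
\end{lemma}

\begin{proof}
Write $h=f\hat h$ with $f=|h|$. Then $\N h=\partial f\otimes\hat h+(\N h)^\perp$ and $\frac12\Delta f^2=f\Delta f+|\partial f|^2$. Completing the square in $(\N h)^\perp$ in \eqref{lin} gives
$$
f^{-1}\la\cL_gh,h\ra\leq\Delta f+\re\la\partial f\otimes\hat h,B(\hat h)\ra+\big(\tfrac14|B(\hat h)^\perp|^2+V(\hat h)\big)f\,.
$$
Now substitute $f=\Phi u$.
\end{proof}

\subsection{Symmetric metrics on $\C^n$}
Let $g_E$ be the Euclidean metric, $s=\log|z|^2$ and $Z=\sum z^i\partial_i$. For $n\geq4$ even, let $\varpi=\sum dz^{2i-1}\wedge dz^{2i}$ and $\eta=\iota_Z\varpi$. On $\C^n\setminus\{0\}$ we have the $g_E$-orthogonal splitting into
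$$
V_0=\C Z\,,\qquad V_1=(\ker\eta)^\perp\,,\qquad V_2=(V_0\oplus V_1)^\perp\,,
$$
of ranks $1$, $1$ and $l:=n-2$. We call a metric \emph{symmetric} if it is $\sum a_i(s)e^{-s}g_E|_{V_i}$, that is,
\begin{equation}\label{sym}
g=e^{-s}a_2\,g_E+(a_0-a_2)|\partial s|^2+e^{-2s}(a_1-a_2)|\eta|^2\,.
\end{equation}
Here $|\eta|^2$ stands for the form $\eta\otimes\bar\eta$, and similarly for $|\partial s|^2$. These metrics are ${\rm Sp}(n/2){\rm U}(1)$-invariant. If $a_1=a_2$ they are ${\rm U}(n)$-invariant, and in that case we also allow $n$ to be odd. Denote $d/ds$ by a prime and set
$$
p_i=(\log a_i)'\,,\qquad x_i=a_0/a_i\,,\qquad\tau_i=p_i-x_i\,,
$$
$$
\mu=x_1+lx_2\,,\qquad w_Z=\tau_1+l\tau_2\,,\qquad b=4(x_2-x_1)^2/x_1\,.
$$
Then $a_0\Delta f=f''+\mu f'$ for a function $f(s)$, and
\begin{equation}\label{xprime}
x_i'=x_i(p_0-p_i)\,.
\end{equation}

\begin{lemma}\label{formula}
The endomorphism $K$ acts on $V_i$ as a scalar $K_i$, and
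\begin{equation}\label{Ki}
\begin{aligned}
-a_0K_0&=p_0'+\mu p_0-x_1^2-lx_2^2+c_1(\tau_1^2+l\tau_2^2)+c_3w_Z^2\,,\\
-a_0K_1&=p_1'+\mu(p_1-2)+lx_1+x_1^2+(c_1+2c_2)\tau_1^2+c_2lb+c_4w_Z\tau_1\,,\\
-a_0K_2&=p_2'+\mu(p_2-1)-x_1+x_2^2+(c_1+2c_2)\tau_2^2+c_1b+c_4w_Z\tau_2\,.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from the invariance. Differentiating the fundamental form of \eqref{sym}, with $d\eta=2\varpi$, we find that the only components of the torsion are
$$
T(Z,X)=\tau_iX\quad(X\in V_i,\ i=1,2)\,,\qquad \eta(T(X,Y))=2\Big(1-\frac{a_2}{a_1}\Big)\varpi(X,Y)\quad(X,Y\in V_2)\,,
$$
where in the second case $T(X,Y)\in V_1$. Hence the eigenvalues on $(V_0,V_1,V_2)$ are
\begin{equation}\label{Qi}
\begin{aligned}
a_0Q^1&=(\tau_1^2+l\tau_2^2,\ \tau_1^2,\ \tau_2^2+b)\,,& a_0Q^2&=(0,\ 2\tau_1^2+lb,\ 2\tau_2^2)\,,\\
a_0Q^3&=(w_Z^2,\ 0,\ 0)\,,& a_0Q^4&=(0,\ w_Z\tau_1,\ w_Z\tau_2)\,.
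\end{aligned}
\end{equation}

To compute $S$ we use the holomorphic filtration $\C Z\subset\ker\eta\subset T^{1,0}$, whose graded pieces are $V_0,V_2,V_1$ in this order. The pieces $V_0$ and $V_1$ are trivial line bundles with metrics $a_0$ and $a_1e^{-2s}$. The piece $V_2$ is the pull-back of the contact distribution of $\C P^{n-1}$, with $a_2$ times the Fubini--Study metric $\partial\bar\partial s$. For the Fubini--Study metric, the curvature of this distribution has trace $l\cdot{\rm Id}$ over $V_2$ and ${\rm Id}$ over $V_1$. So $a_0$ times the $g$-traces of the curvatures of $V_0,V_1,V_2$ are
$$
-p_0'-\mu p_0\,,\qquad-p_1'-\mu(p_1-2)\,,\qquad-p_2'-\mu(p_2-1)\,.
$$
The second fundamental forms are determined by
$$
\N_XZ=x_iX\quad(X\in V_i,\ i=1,2)\,,\qquad(\N_X\eta)(Y)=\frac{a_2}{a_1}\varpi(X,Y)\quad(X,Y\in V_2)\,.
$$
The first formula follows from $g(Z,\cdot)=a_0\bar\partial s$. The second expression is skew by invariance, so it is determined by $d\eta$ and $T$. By the Gauss--Codazzi equations these forms add $x_1^2+lx_2^2$, $-lx_1-x_1^2$ and $x_1-x_2^2$, respectively, to $a_0S$. If $a_1=a_2$, the same computation with the filtration $\C Z\subset T^{1,0}$ applies for any $n$.
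\end{proof}

\subsection{Stable static metrics}
\begin{definition}\label{stable}
A smooth symmetric non-K\"ahler metric $g_B$ on $\C^n$ with $K(g_B)=0$ is \emph{stable} if there are $\gamma,\nu,\sigma>0$ and an integer $d\geq1$ with $d+1>\sigma/\nu$ such that, writing $\rho=|z|^{2\gamma}$ and $D=\rho\,\partial_\rho$, the following hold.
\begin{itemize}
\item[\rm (S1)] $a_i=A_i\rho\,e^{U_i(\rho)}$ for constants $A_i>0$, and $U=(U_i)$ satisfies
$$
U=\sum_{q=1}^dU^{(q)}\rho^{-q\nu}+\tilde U\,,\qquad D^j\tilde U=O(\rho^{-(d+1)\nu})\quad(0\leq j\leq4)
$$
as $\rho\to\infty$, with constant vectors $U^{(q)}$.
\item[\rm (S2)] There are $\kappa\in(0,n-1)$ and a smooth function $y$ of $|z|^2$, with a simple zero at $0$ and positive elsewhere, such that
$$
\m(g_B,y^{-\kappa})\leq-c/(1+\rho)\quad\text{on }\C^n\setminus\{0\}\,.
$$
Moreover, as $\rho\to\infty$, $\log(\rho^\sigma y^{-\kappa})$ converges and its first two $D$-derivatives tend to $0$.
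\end{itemize}
\end{definition}

By (S1), $g_B$ is complete and asymptotic to the cone metric $g_C$ with coefficients $a_i=A_i\rho$. For $\lambda>0$ and a Hermitian form $h$ we set
$$
\phi_\lambda(z):=\lambda^{1/(2\gamma)}z\,,\qquad\cS_\lambda h:=\lambda^{-1}\phi_\lambda^*h\,.
$$
Then $\cS_\lambda g_C=g_C$, and $\cS_\lambda g_B\to g_C$ as $\lambda\to\infty$, so that $K(g_C)=0$. If $g_t$ solves \eqref{HCF}, then so does $\cS_\lambda g_{\lambda t}$.

\begin{lemma}\label{barrier}
If $g_B$ is stable, there is a smooth positive function $\Phi_B$ on $\C^n$, equal to $\rho^{-\sigma}$ for large $\rho$, such that $\m(g_B,\Phi_B)\leq-c/(1+\rho)$. Moreover, $\m(g_C,\rho^{-\sigma})\leq-c/\rho$.
\end{lemma}

\begin{proof}
Take $\Phi=(y+\delta)^{-\kappa}$. At the origin $\Delta y$ and $n|\partial y|^2/y$ have the same positive limit. Since $\kappa+1<n$, on a fixed small ball we get
$$
\m(g_B,\Phi)\leq-c(y+\delta)^{-1}+C(y+\delta)^{-1/2}+C\leq-1
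$$
for all small $\delta>0$. Outside this ball, $(1+\rho)\m(g_B,\Phi)$ converges uniformly to $(1+\rho)\m(g_B,y^{-\kappa})$ as $\delta\to0$. Fix a small $\delta$, multiply $\Phi$ by a constant so that $\log(\rho^\sigma\Phi)\to0$, and cut off this logarithm on a distant dyadic shell. This gives $\Phi_B$. The last claim follows by scaling.
\end{proof}

\section{Formation of singularities}
The aim of this section is to prove the following.

\begin{theorem}\label{glue}
Let $n\geq5$ and let $g_B$ be a stable static metric on $\C^n$. Then $g_B$ and $\nu$ have the property stated in Theorem \ref{main}.
\end{theorem}

Fix $(M,\hat g)$, $p$ and $k$, and a holomorphic chart centred at $p$ whose image contains $\{\rho\leq2\}$. We shift time so that $t\in[t_0,0)$, with $|t_0|$ small. All constants in this section are independent of $t_0$. Set
$$
L(t):=|t|^{k/\nu}\,,\qquad N_0:=k\sigma/\nu\,.
$$
Let $R_B$ be a smooth positive function on $\C^n$ equal to $\rho$ for $\rho\geq1$. On $\{\rho\leq2\}$ define
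$$
R:=L\,R_B\circ\phi_{1/L}\,,\qquad\Phi:=L^{-\sigma}\Phi_B\circ\phi_{1/L}\,,
$$
and extend both to smooth positive functions, independent of $t$ outside $\{\rho\leq1\}$. Near $p$, the function $R$ is comparable to $\rho+L$. Everywhere, $\Phi$ is comparable to $R^{-\sigma}$. We also set
$$
\hR:=R+|t|\,,\qquad\vartheta:=\hR^kR^{-\nu}\,.
$$
Since $R\geq cL$ and $k>\nu$, the function $\vartheta$ is bounded. From $\vartheta\,(R/\hR)^\nu=\hR^{k-\nu}$ we get
\begin{equation}\label{gain}
\vartheta^a\,R/\hR\leq C\hR^{(k-\nu)\min\{a,1/\nu\}}\qquad(a>0)\,.
\end{equation}
We fix $\epsilon_0\in(0,\frac12)$ with $2\epsilon_0<(k-\nu)\min\{1,\,1/\nu,\,d+1-\sigma/\nu\}$.

Derivatives and parabolic H\"older norms are called \emph{scaled} if they are computed after dividing the metric and the time by $R$. The H\"older norms at a point are taken on the backward parabolic cylinder of radius $cR^{1/2}$, intersected with $\{t\geq t_0\}$. On such a cylinder, $R$ and $\hR$ vary by a bounded factor.

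\subsection{An approximate solution}
\begin{lemma}\label{approx}
There are smooth Hermitian metrics $\bar g_t$ on $M$, equal to $\hat g$ outside $\{\rho\leq2\}$, such that:
\begin{itemize}
\item[\rm (i)] on $\{\rho\leq1\}$, the difference $\bar g-\cS_{1/L}g_B$ is $O(\hR^{\epsilon_0})$ in the scaled $C^2$ norm;
\item[\rm (ii)] $|\partial_t\bar g|\leq C/\hR$, and in scaled coordinates $\cL_{\bar g}$ is uniformly elliptic, with bounded and uniformly Lipschitz coefficients;
\item[\rm (iii)] the error $E:=-K(\bar g)-\partial_t\bar g$ satisfies
$$
|E|+R^{1/2}|\N E|+R|\partial_tE|\leq CR^{-1-\sigma}\hR^{N_0+2\epsilon_0}\,.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Write a symmetric metric as $a_i=A_i\rho\,e^{u_i}$. If $g_B$ is ${\rm U}(n)$-invariant we impose $u_1=u_2$. By \eqref{Ki}, the flow takes the form
$$
\rho\,\partial_tu=\cF[u]\,,
$$
where $\cF$ is a smooth function of $(u,Du,D^2u)$ with $\cF[0]=0$. Its linear part $\mathcal I(D)$ is a matrix polynomial with leading term $\gamma^2A_0^{-1}D^2$. Since $\det\mathcal I\not\equiv0$, the operator $\mathcal I(D)$ maps the space of vector-valued functions $\rho^a\cdot(\text{polynomial in }\log\rho)$ onto itself, for every $a\in\R$.

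We say that a monomial $|t|^{kq-j}\rho^{j-q\nu}(\log\rho)^i$, with $0\leq j\leq kq$, has \emph{order} $q$ and \emph{level} $j$. Orders and levels add under products and are preserved by $D$. The operator $\rho\,\partial_t$ preserves the order, raises the level by one, and kills the level $kq$. We construct finite sums $u^{(q)}$ of monomials of order $q$, for $q=1,\dots,d$, such that
\begin{equation}\label{formal}
\rho\,\partial_tu^{(q)}=\mathcal I(D)u^{(q)}+\cF_q\,,
\end{equation}
where $\cF_q$ is the part of order $q$ in the Taylor expansion of $\cF[u^{(1)}+\dots+u^{(q-1)}]$. As the level $0$ part of $u^{(q)}$ we take $U^{(q)}(\rho/L)^{-q\nu}$. Then \eqref{formal} holds at level $0$, because $\cF[U]=0$. The levels $1,\dots,kq$ are solved successively using the surjectivity of $\mathcal I(D)$.

Let $v^{(q)}$ be the part of $u^{(q)}$ of positive level, $v=\sum v^{(q)}$ and $\hat U=U(\rho/L)$. Let $\chi$ be a cut-off function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $g^\sharp$ be the symmetric metric given by
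$$
u=\hat U+\chi(\rho/L)\,v\,,
$$
and set $\bar g=(1-\chi(\rho))g^\sharp+\chi(\rho)\hat g$. For $\rho\leq L$ this is the smooth metric $\cS_{1/L}g_B$.

In the following estimates, $\lesssim$ allows a constant and a fixed power of $1+|\log\hR|$. Note that $|\log R|\lesssim1$. For $L\leq\rho\leq2$ we have
\begin{equation}\label{vq}
|v^{(q)}|\lesssim\vartheta^qR/\hR\,,\qquad|\hat U|\leq C\vartheta\,,\qquad|\tilde U(\rho/L)|\leq C\vartheta^{d+1}\,.
\end{equation}
These bounds persist after applying up to four of the operators $D$ and $\hR\,\partial_t$, at most two of them being time derivatives. Indeed, the monomials are polynomial in $t$, and the remainder carries the factor $|t|^{k(d+1)}$ with $k(d+1)\geq2$. For $\rho\leq L$ we have $|\partial_t\bar g|\leq C/|t|$, and $|t|$ is comparable to $\hR$. Together with \eqref{gain}, this gives (i) and (ii).

For $2L\leq\rho\leq1$ we use $\cF[\hat U]=0$ to write
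$$
\cF[\hat U+v]=\int_0^1d\cF_{\hat U+\lambda v}(v)\,d\lambda\,,
$$
and we expand by Taylor's formula. By \eqref{formal}, the terms of order at most $d$ add up to $\rho\,\partial_t\sum u^{(q)}$. Each remaining term has order at least $d+1$ and contains a factor $D^jv^{(q)}$. By \eqref{vq} such a term is $\lesssim\vartheta^{d+1}R/\hR$, and so is $\rho\,\partial_t\tilde U(\rho/L)$. Hence
\begin{equation}\label{err}
R|E|\lesssim\vartheta^{d+1}R/\hR\,.
\end{equation}
For $\rho\leq2L$, the function $\vartheta$ is comparable to $1$, and \eqref{err} follows directly from $K(g_B)=0$, \eqref{vq} and (ii). The scaled first derivatives of $E$ are estimated in the same way. Since $\vartheta^{\sigma/\nu}=R^{-\sigma}\hR^{N_0}$, \eqref{gain} and \eqref{err} give (iii) on $\{\rho\leq1\}$. Elsewhere, (iii) only says that $E$ is bounded in $C^1$.
\end{proof}

From now on, norms on $M$ refer to $\bar g$. We have $|\partial R|^2\leq CR$, $|\Delta R|+|\partial_tR|\leq C$ and $|\partial_t\log\Phi|\leq C/\hR$. By Lemmas \ref{barrier} and \ref{approx}(i), and by the continuity of $\m$, we have $\m(\bar g,\Phi)\leq-c/R$ wherever $\hR$ is small. Elsewhere $\m$ is bounded. Thus, if
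\begin{equation}\label{lineq}
\partial_th-\cL_{\bar g}h=f\,,
\end{equation}
Lemma \ref{kato} shows that $u=|h|/\Phi$ satisfies, wherever $u>0$,
\begin{equation}\label{P}
\cP u:=\partial_tu-\Delta u-C_0R^{-1/2}|\partial u|+\frac{c_0}Ru-\frac{C_0}{\hR}u\leq\frac{|f|}\Phi\,,
\end{equation}
for fixed $c_0,C_0>0$. We will use the following comparison principle. Suppose that $\psi>0$, $\cP\psi>0$ and $\cP\psi\geq|f|/\Phi$ on a compact space-time region, and that $u\leq\psi$ on its parabolic boundary. Then $u\leq\psi$ on the region. Indeed, at a maximum $\lambda>1$ of $u/\psi$ we would have $\cP u\geq\lambda\cP\psi>|f|/\Phi$.

\subsection{The linear equation on the cone}
Consider the equation
\begin{equation}\label{cone}
\partial_th=\cL_{g_C}h\qquad\text{on }\C^n\setminus\{0\}\,.
\end{equation}
No symmetry is imposed on $h$. In this case $u=\rho^\sigma|h|$ satisfies $\cP_Cu\leq0$, where $\cP_Cu=\partial_tu-\Delta u-C_0\rho^{-1/2}|\partial u|+c_0u/\rho$. Let $N_1=N_0+2$ and, for $a\in\{0,1\}$ and $t\in[-1,-\frac12]$,
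$$
\psi_a:=\big(\rho+a(t+1)\big)^{-\delta}\big(1+\rho+\Lambda(t+1)\big)^{N_1}\,.
$$
A direct computation gives
$$
\frac{\cP_C\psi_a}{\psi_a}\geq\frac{c_0-C\delta}\rho+\frac{N_1\Lambda-C}{1+\rho+\Lambda(t+1)}\,.
$$
We fix $\delta\in(0,1)$ small and $\Lambda$ large, so that this is positive. Let $\cX$ be the completion of the space of smooth compactly supported Hermitian forms on $\C^n\setminus\{0\}$ in the norm
$$
\|h\|_\cX:=\sup\rho^{\sigma+\delta}(1+\rho)^{-N_1}|h|_{g_C}\,.
$$

Given compactly supported data at $t=-1$, we solve \eqref{cone} with Dirichlet conditions on an exhausting sequence of shells. Comparing with constants and with $\psi_1$, we obtain in the limit a solution with $|h|\leq C\rho^{-\sigma}$ and
\begin{equation}\label{semi}
|h(t)|\leq\|h(-1)\|_\cX\,\rho^{-\sigma}\psi_1\,.
\end{equation}
By density, every datum in $\cX$ has a solution which satisfies \eqref{semi} and is $o(\rho^{-\sigma}\psi_0)$ at both ends, uniformly in $t$. Comparison with small multiples of $\psi_0$ shows that the solution is unique in this class. We thus have a bounded operator
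$$
\cU:\cX\to\cX\,,\qquad h(-1)\mapsto\cS_{1/2}\,h(-\tfrac12)\,.
$$

\begin{lemma}\label{spec}
There are $N\in(N_0,N_0+\epsilon_0)$ and a finite rank projection $\Pi$ of $\cX$, commuting with $\cU$, such that the spectrum of $2^{N-\sigma}\cU$ lies outside the closed unit disc on $\Pi\cX$, and inside the open unit disc on $\ker\Pi$.
\end{lemma}

\begin{proof}
By \eqref{semi}, for $\|h\|_\cX\leq1$,
$$
\rho^{\sigma+\delta}(1+\rho)^{-N_1}|\cU h|\leq2^{\sigma+\delta-N_1}\Big(\frac\rho{1+\rho}\Big)^\delta\Big(\frac{2+\Lambda+\rho}{1+\rho}\Big)^{N_1}\,.
$$
The right-hand side tends to $0$ as $\rho\to0$ and to $2^{\sigma+\delta-N_1}$ as $\rho\to\infty$. By interior estimates, $\cU$ followed by multiplication by a compactly supported function is compact. So the essential spectral radius of $\cU$ is at most $2^{\sigma+\delta-N_1}$, which is less than $2^{\sigma-N_0-1}$. Hence the part of the spectrum of modulus at least $2^{\sigma-N_0-1}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Choose $N$ so that none of them has modulus $2^{\sigma-N}$, and let $\Pi$ be the spectral projection of those of larger modulus. It is real, since this set is invariant under conjugation.
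\end{proof}

By density, we can fix a finite-dimensional space $F$ of smooth compactly supported Hermitian forms such that $\Pi:F\to\Pi\cX$ is an isomorphism.

\subsection{The linear equation on $M$}
Set
$$
W:=\Phi\hR^N\,,\qquad\|h\|:=\sup\frac{|h|}W\,,\qquad[f]:=\sup\frac{R|f|}W\Big(\frac{|t|}{\hR}\Big)^{1/2}\,.
$$
Note that $W\leq C\vartheta^{\sigma/\nu}\hR^{N-N_0}\leq C\hR^{N-N_0}$. We call the times $-2^{-j}$, $j\in\mathbb Z$, \emph{dyadic}.

\begin{prop}\label{inverse}
Let $t_0$ be a dyadic time close enough to $0$. For every locally H\"older continuous $f$ on $M\times[t_0,0)$ with $[f]<\infty$, equation \eqref{lineq} has a unique solution $h=\cG f$ with $\|h\|<\infty$ and $\cS_{|t_0|}h(t_0)\in F$. Moreover, $\|\cG f\|\leq C[f]$.
\end{prop}

Here it is understood that $h(t_0)$ vanishes outside the chart.

\begin{proof}
Let $\chi_t$ be a cut-off function supported in $\{L\leq\rho\leq1\}$ and equal to $1$ on $\{2L\leq\rho\leq\frac12\}$. We consider solutions of \eqref{lineq} with $\cS_{|t_0|}h(t_0)\in F$ of two kinds. The first are defined on $[t_0,0)$ and have $\|h\|<\infty$. The second are defined on $[t_0,t_1]$, with $t_1>t_0$ dyadic, and satisfy
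\begin{equation}\label{final}
\Pi\,\cS_{|t_1|}\big(\chi_{t_1}h(t_1)\big)=0\,.
\end{equation}
We claim that $\|h\|\leq C[f]$ for both kinds, with $C$ independent of $t_0$ and $t_1$.

\medskip
\emph{Step 1.} Let $A$ be large. On $\{R\leq|t|/A\}$ we have
$$
\cP(|t|^N)\geq|t|^N\Big(\frac{c_0}R-\frac{N+C_0}{|t|}\Big)\geq\frac{c_0|t|^N}{2R}\,.
$$
On $\{R\geq A|t|\}$ the function $\psi=R^N\big(2-(A|t|/R)^{1/2}\big)$ lies between $R^N$ and $2R^N$, and
$$
\cP\psi\geq R^{N-1}\Big(\tfrac12(AR/|t|)^{1/2}-C\Big)\geq R^{N-1}(R/|t|)^{1/2}\,,
$$
because here $C$ does not depend on $A$. We may assume that $h(t_0)$ is supported in the region $\mathcal A=\{|t|/A\leq R\leq A|t|\}$. The comparison principle then gives
\begin{equation}\label{red}
\|h\|\leq C\Big([f]+\sup_{\mathcal A}|h|/W\Big)\,.
\end{equation}

\emph{Step 2.} If the claim fails, there is a sequence of solutions with $t_0\to0$, $\|h\|=1$ and $[f]\to0$. By \eqref{red}, each of them has a point of $\mathcal A$ where $|h|/W\geq c$. The time of this point lies in an interval $[-\lambda,-\lambda/2]$ of the domain, with $-\lambda$ dyadic and $\lambda\to0$. Consider the rescaled solutions
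$$
\lambda^{\sigma-N}\cS_\lambda h(\lambda t)\,.
$$
Since $L(\lambda t)/\lambda\to0$, the metrics $\cS_\lambda\bar g_{\lambda t}$ converge to $g_C$ in $C^2$, locally on $(\C^n\setminus\{0\})\times(-\infty,0)$. The rescaled right-hand sides tend to $0$ locally uniformly.

Pass to a subsequence. Then the rescaled initial time is either constant or tends to $-\infty$. In the first case the initial data converge smoothly, since $\dim F<\infty$. Likewise, the rescaled final time is either a constant dyadic time or tends to $0$. By parabolic $L^p$ estimates, the rescaled solutions converge locally uniformly, including at the constant endpoints. The limit is a solution $h_\infty\neq0$ of \eqref{cone} with
$$
|h_\infty|\leq\rho^{-\sigma}(\rho+|t|)^N\,.
$$
Since $\delta>0$ and $N<N_1$, this solution lies in the uniqueness class of the previous subsection. Therefore
$$
h_j:=2^{j(N-\sigma)}\cS_{2^{-j}}h_\infty(-2^{-j})
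$$
is a bounded orbit of $2^{N-\sigma}\cU$ in $\cX$, indexed by an interval of integers.

If there is no last index, boundedness and Lemma \ref{spec} give $\Pi h_j=0$ for all $j$. Suppose there is a last index. The rescaled forms in \eqref{final} are bounded by $C\rho^{-\sigma}(1+\rho)^N$ and converge locally uniformly, hence in $\cX$. So $\Pi h_j=0$ for the last index, and then for all $j$, because $\cU$ is invertible on $\Pi\cX$.

If there is a first index, the corresponding $h_j$ lies in $F\cap\ker\Pi=\{0\}$. Otherwise $h_j=(2^{N-\sigma}\cU)^ih_{j-i}\to0$ as $i\to\infty$. In all cases every $h_j$ vanishes, and $h_\infty=0$ by uniqueness. This contradiction proves the claim.

\medskip
\emph{Step 3.} For $f=0$, the map sending the initial datum in $F$ to the left-hand side of \eqref{final} is injective by the claim. Hence it is onto $\Pi\cX$. So a solution of the second kind exists for every $f$ and every $t_1$. Letting $t_1\to0$ we obtain $\cG f$. Its uniqueness, and hence the linearity of $\cG$, follows from the claim for solutions of the first kind.
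\end{proof}

\subsection{Proof of Theorem \ref{glue}}
For $\beta\in(0,1)$, let $\|h\|_{X_\beta}$ be the supremum of $W^{-1}$ times the scaled $C^{\beta,\beta/2}$ norms of $h$ and of its first two spatial derivatives. Let $\|f\|_{Y_\beta}$ be the supremum of $RW^{-1}$ times the scaled $C^{\beta,\beta/2}$ norm of $f$. The operator $\cL_{\bar g}$ has scalar principal symbol, and all norms on $F$ are equivalent. So Proposition \ref{inverse} and the Schauder estimates give
$$
\|\cG f\|_{X_\beta}\leq C\|f\|_{Y_\beta}\,.
$$
By Lemma \ref{approx}(iii), $E$ and its scaled first derivatives are bounded by $CR^{-1}W\hR^{\epsilon_0}$. Thus $\|\cG E\|_{X_{1/2}}\leq C$. Since $\hR^{\epsilon_0}(|t|/\hR)^{1/2}\leq|t|^{\epsilon_0}$, we also have $\|\cG E\|\leq C[E]\leq C|t_0|^{\epsilon_0}$. By interpolation,
$$
\|\cG E\|_{X_{1/4}}\to0\qquad\text{as }t_0\to0\,.
$$

Let $\mathcal N(h)=-K(\bar g+h)+K(\bar g)-\cL_{\bar g}h$. Since $W$ is bounded, for $h_1,h_2$ in a small ball of $X_{1/4}$ we have
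$$
\|\mathcal N(h_1)-\mathcal N(h_2)\|_{Y_{1/4}}\leq C\big(\|h_1\|_{X_{1/4}}+\|h_2\|_{X_{1/4}}\big)\|h_1-h_2\|_{X_{1/4}}\,.
$$
Hence, for $|t_0|$ small, $h\mapsto\cG(E+\mathcal N(h))$ is a contraction of a small ball. If $h$ is its fixed point, then $g=\bar g+h$ is a family of Hermitian metrics solving \eqref{HCF} on $[t_0,0)$. The initial metric is smooth, so $g$ is smooth.

The scaled $C^2$ norm of $h$ is at most $CW\leq C\hR^{N-N_0}$. Together with Lemma \ref{approx}(i), this shows that $\cS_Lg_t\to g_B$ in $C^2_{\rm loc}$. It also gives $|\Omega|+|T|^2\leq C/R\leq C/L$. Since $g_B$ has non-zero torsion, we obtain item (iii) of Theorem \ref{main}. Schauder bootstrapping bounds all the scaled derivatives of $g$ for $t\geq t_0/2$, which gives (ii) and (iv).

It remains to arrange (i). Fix a chart $\check z$ centred at $p$ and a small $r>0$. Apply the construction to $r^{-2}\hat g$ in the chart $z=\check z/r$, with $|t_0|$ small depending on $r$, and then scale back. On $\{\rho\leq2\}$, the coefficients of the initial metric in the chart $z$ satisfy $|\partial^jg|\leq C|z|^{-2-j}$ for $j\leq2$, with $C$ independent of $r$ and $t_0$. As $n\geq5$, they are bounded in $W^{2,2}$. After scaling back, the initial metric differs from $\hat g$ only on a ball of radius $O(r)$, and by $O(r^{n-2})$ in $W^{2,2}$. The existence time is $r^2|t_0|$. \qed

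\section{Applications}
We now construct stable static metrics. By \eqref{xprime} and \eqref{Ki}, the equation $K=0$ is an autonomous real-analytic system for $(x_1,x_2,p_0,p_1,p_2)$. It has the invariant subsystem $x_1=x_2$, $p_1=p_2$ of ${\rm U}(n)$-invariant metrics. The Euclidean metric is the equilibrium $x_i=p_i=1$.

We will use the following elementary fact. Let $X'=f(X)$ be a scalar equation with $f\in C^r$, $r\geq 2$, $f(0)=0$ and $\frac{df}{dX}(0)=-\lambda<0$. Then
\begin{equation}\label{scalar}
\text{every solution tending to $0$ is a $C^{r-1}$ function of $e^{-\lambda s}$.}
\end{equation}
Indeed, for a non-zero solution, $e^{-\lambda s}$ is a constant multiple of $X\exp\int_0^X\big(-\frac\lambda{f(\xi)}-\frac1\xi\big)d\xi$.

\subsection{Static metrics in large dimension}
We recall Fenichel's theorem \cite{F}. Consider a smooth system
$$
X'=f(X,P,\varepsilon)\,,\qquad\varepsilon P'=G(X,P,\varepsilon)\,.
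$$
Suppose that $G(X,P^0(X),0)=0$ for $X$ near a compact convex set, and that the eigenvalues of $\partial_PG$ have negative real part there. Then, for each finite $r$ and all small $\varepsilon>0$, there is a locally invariant $C^r$ graph $P=P^\varepsilon(X)$ over that set, and $P^\varepsilon\to P^0$ in $C^r$ as $\varepsilon\to0$.

\begin{prop}\label{large}
In each of the cases {\rm (a)}, {\rm (b)}, {\rm (c)}, a stable static metric exists on $\C^n$ for all large $n$, with $n$ even in case {\rm (c)}.
\end{prop}

\begin{proof}
Let $\varepsilon=1/l$. We first put \eqref{xprime} and $K=0$ in the form above.

\emph{Case} (a). Set $x_1=x_2=1+\varepsilon X$, $p_0=1+\varepsilon P_0$ and $p_1=p_2=1+\varepsilon P_2$. Up to smooth terms of order $\varepsilon$, the system is
$$
X'=P_0-P_2\,,\qquad\varepsilon P_0'=-P_0+X-c_3(P_2-X)^2\,,\qquad\varepsilon P_2'=-P_2\,.
$$
On the graph of $P^0$ it reduces to $X'=X-c_3X^2$. This has an orbit from $0$ to $1/c_3$.

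\emph{Case} (b). Set $x_1=x_2=X$ and $p_1=p_2$. Up to terms of order $\varepsilon$,
$$
X'=X(p_0-p_2)\,,\qquad\varepsilon p_0'=-X(p_0-X)-c_1(p_2-X)^2\,,\qquad\varepsilon p_2'=-X(p_2-1)\,.
$$
The reduced equation is $X'=(X-1)\big(X-c_1(X-1)\big)$. It has an orbit from $1$ to $c_1/(c_1-1)>0$.

\emph{Case} (c). Set $x_1=Y$, $x_2=1+\varepsilon X$, $p_0=1+\varepsilon P_0$ and $p_2=1+\varepsilon P_2$. Up to terms of order $\varepsilon$, we have $b=4(Y-1)^2/Y$ and
$$
\begin{gathered}
X'=P_0-P_2\,,\qquad Y'=Y(1-p_1)\,,\qquad\varepsilon P_0'=-P_0+X-Y+Y^2-c_1(p_1-Y)^2\,,\\
\varepsilon p_1'=-p_1+2-Y-c_2b\,,\qquad\varepsilon P_2'=-P_2-1+Y-c_1b\,.
\end{gathered}
$$
The reduced system is
$$
Y'=(Y-1)\big(Y+4c_2(Y-1)\big)\,,\qquad X'=X+f_0(Y)\,,
$$
for a smooth function $f_0$ with $f_0(1)=0$. It has a saddle with $Y=4c_2/(1+4c_2)>0$. One branch of the stable manifold of this saddle comes from $(X,Y)=(0,1)$.

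\medskip
In all three cases $\partial_PG$ is triangular with negative diagonal. The reduced orbit starts at a source with linear part the identity, and arrives along a one-dimensional stable manifold with eigenvalue $-1$. Such an orbit persists under $C^1$-small perturbations. So, for any fixed $r$ and all large $n$, Fenichel's theorem gives an orbit of the full system on the invariant graph. Its initial equilibrium is the Euclidean one, by the local uniqueness in the implicit function theorem. Integrating $(\log a_0)'=p_0$ and setting $a_i=a_0/x_i$, we obtain a symmetric metric $g_B$ on $\C^n\setminus\{0\}$ with $K(g_B)=0$. It is not K\"ahler, because at the final equilibrium $w_Z\neq0$ in case (a) and $\tau_1\neq0$ in cases (b) and (c).

\medskip
\emph{Smoothness at the origin.} The unstable manifold of the Euclidean equilibrium is analytic. It has dimension $1$ in cases (a), (b) and dimension $2$ in case (c). We have $\cL_{g_E}=\Delta$, and the symmetric tensors
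$$
\big|\partial|z|^2\big|^2-\tfrac1n|z|^2g_E\,,\qquad|\eta|^2-\tfrac1n|z|^2g_E
$$
are harmonic. The first of them is ${\rm U}(n)$-invariant. They give independent solutions of the linearized system which are proportional to $e^s$. Hence the linear part of the flow on the unstable manifold is exactly the identity. By Poincar\'e's linearization theorem, the flow there is analytically conjugate to its linear part. So the $x_i$ and $p_i$ are analytic functions of $e^s=|z|^2$, equal to $1$ at $0$. It follows that the functions $e^{-s}a_i$ are analytic in $|z|^2$, with a common positive value at $0$. By \eqref{sym}, $g_B$ is smooth on $\C^n$.

\medskip
\emph{Stability.} Along the orbit, $x_i$, $1/x_i$, $p_i$ and $p_i'$ are bounded. In cases (a) and (c), so is $l\tau_2$. The bounds are determined by the reduced orbit, so they do not depend on $n$ or $r$, once $n$ is large in terms of $r$. By \eqref{Qi}, we have $a_0|T|^2\leq Cn$ in all cases, and $a_0(|w|^2+\|Q^1\|)\leq C$ in cases (a) and (c).

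We also have $a_0\|\Omega\|\leq C$. To see this, dilate and rescale so that $|z|=1$ and $a_0=1$ at the given point. By \eqref{sym}, the matrices $g$ and $g^{-1}$, and the first two derivatives of $g$ in unit directions, are then bounded in operator norm independently of $n$.

Since $\mu\geq n/C$, Lemma \ref{bounds} gives
$$
a_0\,\m(g_B,|z|^{-2\kappa})\leq\kappa^2-\kappa n/C_1+C_1\kappa\sqrt n+C_1n\,,
$$
where $C_1$ depends only on the $c_i$. Fix an integer $\kappa\geq2C_1^2$, and then $r=2\kappa+5$. For large $n$ the right-hand side is at most $-1$, and $\kappa<n-1$.

At the final equilibrium, \eqref{xprime} shows that the $p_i$ have a common value $\gamma$. Let $-\lambda$ be the eigenvalue along which the orbit arrives. Both $\gamma$ and $\lambda$ tend to $1$ as $n\to\infty$. Applying \eqref{scalar} on the stable curve in the invariant graph, we see that $\log(e^{-\gamma s}a_i)$ is a $C^{r-1}$ function of $e^{-\lambda s}$. Taylor's formula gives (S1) with $\nu=\lambda/\gamma$ and $d=2\kappa$. Condition (S2) holds with $y=|z|^2$ and $\sigma=\kappa/\gamma$. Finally, $\sigma/\nu=\kappa/\lambda<d+1$.
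\end{proof}

\subsection{An explicit static metric for the HCF}
Let $(c_i)=(\frac12,-\frac14,-\frac12,1)$ and $n\geq3$. For $y>0$ set
$$
\alpha=\frac2{n-2}\,,\qquad\zeta=\frac y{1+y}\,,\qquad\theta=\alpha\zeta\,,\qquad r=1+\theta\,,
$$
and denote $y\,d/dy$ by a dot. The positive function
\begin{equation}\label{x}
x(y):=\frac{n\big(1+(1+\alpha)y\big)}{y^n(1+y)^{1+\alpha}}\int_0^y\frac{\tau^{n-1}(1+\tau)^{2+\alpha}}{\big(1+(1+\alpha)\tau\big)^2}\,d\tau
\end{equation}
is analytic at $0$ and solves the linear equation
\begin{equation}\label{xeq}
2r\dot x=n\big(2-(1+r^2)x\big)\,,\qquad x(0)=1\,.
\end{equation}
It tends to $x_*=2/(1+(1+\alpha)^2)$ as $y\to\infty$. We define a ${\rm U}(n)$-invariant metric $g_B$ by
\begin{equation}\label{gB}
y'=xy\,,\qquad a_1=a_2=y(1+y)^\alpha\,,\qquad a_0=x\,a_2\,.
\end{equation}

\begin{prop}\label{explicit}
For every $n\geq3$, the metric $g_B$ is smooth and complete on $\C^n$, it is not K\"ahler, and $K(g_B)=0$.
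\end{prop}

\begin{proof}
Since $x(0)=1$, the function $y$ is analytic in $|z|^2$, with a simple zero at $0$. So $g_B$ is smooth by \eqref{sym}. It is complete because $a_0$ grows exponentially in $s$. Writing $p=p_0$ and $q=p_2$, we have $q=xr$, $p=xr+\dot x$ and $\tau_2=x\theta\neq0$. By \eqref{Ki}, we must show that
$$
\begin{aligned}
E_0&:=p'+mx(p-x)-\tfrac12m(m-1)(q-x)^2\,,\\
E_2&:=q'+mxq-nx+x^2+m(q-x)^2
\end{aligned}
$$
vanish. From \eqref{xeq} and $\dot\theta=\theta-\frac{n-2}2\theta^2$ we get
$$
E_2=x^2\big(-\tfrac n2(1+r^2)+nr+\tfrac n2\theta^2\big)=0\,.
$$
Equation \eqref{xeq} also shows that $G:=pq+\frac{m-1}2q^2-nx+\frac n2x^2$ vanishes. Using only $x'=x(p-q)$, one checks the identity
$$
G'+mqG=qE_0+\big(p+(m-1)q\big)E_2\,.
$$
Hence $E_0=0$.
\end{proof}

\begin{lemma}\label{xi}
Let $n\geq12$ and $\xi=\dot x/x$. Then
$$
-2\dot\theta\leq\xi\leq0\,,\qquad-\ddot x/x\leq n\dot\theta\,,\qquad(1-x)/x\leq\theta+\theta^2/2\,.
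$$
\end{lemma}

\begin{proof}
Differentiating \eqref{xeq} gives
$$
\dot\xi+\xi^2=\ddot x/x=-a\xi-n\dot\theta\,,\qquad a:=\dot\theta/r+\tfrac n2(r+1/r)\geq n\,.
$$
Here $\dot\theta=\alpha\zeta(1-\zeta)>0$ and $|\ddot\theta|\leq\dot\theta$. Since $\xi=-\frac n{n+1}\alpha y+O(y^2)$, the bounds on $\xi$ hold strictly for small $y$. At a first zero of $\xi$ we would have $\dot\xi=-n\dot\theta<0$. At a first zero of $\xi+2\dot\theta$, the derivative of this function would be at least $\dot\theta(n-4\dot\theta-2)>0$. Both are impossible. The second inequality now follows from $\xi\leq0$. So does the third, since \eqref{xeq} reads $(1-x)/x=\theta+\theta^2/2+r\xi/n$.
\end{proof}

\begin{prop}\label{twelve}
For $n\geq12$ the metric $g_B$ is stable, with $\nu=(n-2)/n$.
\end{prop}

\begin{proof}
By \eqref{x}, for large $y$ we have $x=f_1(1/y)+y^{-n-\alpha}f_2(1/y)$ with $f_1,f_2$ analytic at $0$. Applying \eqref{scalar} to the equation $(1/y)'=-x/y$ gives (S1) with
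$$
\gamma=(1+\alpha)x_*\,,\qquad\nu=\frac1{1+\alpha}=\frac{n-2}n\,,\qquad d=4\,.
$$
It also shows that $y$ is asymptotic to a multiple of $\rho^\nu$, with derivatives. We take $\kappa=4$ and $\sigma=4\nu$. It remains to prove that $\m(g_B,y^{-4})\leq-x^2/a_0$.

\medskip
Fix a point and rescale the metric so that $x^2/a_0=1$ there. Let $e_0,\dots,e_m$ be a unitary frame with $e_0=Z/|Z|$. Then $e_0f=\dot f$ and $\Delta f=\ddot f+(m+\xi)\dot f$ for radial functions, and
$$
T(X,Y)=\theta\big(e^0(X)Y-e^0(Y)X\big)\,,\qquad w=m\theta\,e^0\,.
$$
For $\Phi=y^{-4}$ we have $\partial\log\Phi=-4e^0$ and
\begin{equation}\label{t1}
\Delta\Phi/\Phi=16-4(m+\xi)\leq16-4m+8\dot\theta\,.
\end{equation}
Let $|h|=1$. Write $H=\tr h$ and $he_0=ue_0+v$ with $v\perp e_0$, and let $\tilde h$ be the block of $h$ on $e_0^\perp$. Thus $u^2+2|v|^2+|\tilde h|^2=1$.

\medskip
\emph{First order terms.} With the notation \eqref{varT}, let $J=\tr\big(h\mathcal T(e_0,\cdot)\big)$. The variations of $\la Q^i,h\ra$, for $i=1,\dots,4$, are the real parts of
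$$
2\theta\big(\mathcal W(he_0)+J\big)\,,\qquad4\theta J\,,\qquad2m\theta\,\mathcal W(he_0)\,,\qquad\theta\big(mJ+H\mathcal W(e_0)-\mathcal W(he_0)\big)\,.
$$
Therefore
$$
\begin{aligned}
\re\la\N h,B(h)\ra&=\theta\re\big(mJ-m\mathcal W(he_0)+H\mathcal W(e_0)\big)\\
&=\theta\re\Big(m\tr(h\N_0h)+\sum_j\tr(C_j\N_jh)\Big)\,,
\end{aligned}
$$
where $F_j=e_0\otimes e^j$ and
$$
C_j=m[h,F_j]-HF_j+\big(\delta_{j0}H-m\,e^j(he_0)\big){\rm Id}\,.
$$
We have $\sum|[h,F_j]|^2=n|he_0|^2+1-2uH$ and $\sum\la[h,F_j],F_j\ra=nu-H$. It follows that
$$
\sum|C_j|^2=2nm^2|he_0|^2+m^2+4mH^2-(6m^2+2m)uH\,,\qquad\tr(C_0h)=H^2-nuH\,.
$$
Since $|he_0|\leq1$, we obtain
\begin{equation}\label{t2}
\begin{aligned}
\re\la\partial\log\Phi\otimes h,B(h)\ra&=-4\theta\big(m+H^2-nuH\big)\,,\\
\tfrac14|B(h)^\perp|^2&\leq\tfrac14\theta^2\big(2nm^2+m^2+4mH^2-(6m^2+2m)uH\big)\,.
\end{aligned}
\end{equation}

\emph{Zeroth order terms.} For any metric and any torsion of the form $T(X,Y)=\beta(X)Y-\beta(Y)X$, we have $Q=m|\beta|^2g-\frac{mn}2\beta\otimes\bar\beta$. Hence
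\begin{equation}\label{t3}
V_Q(h)=\theta^2\big(\tfrac{mn}2|he_0|^2-m\,uH\big)\leq\theta^2\big(\tfrac{mn}2-m\,uH\big)\,.
\end{equation}
Next, $g_B$ is $(1+y)^\alpha$ times the K\"ahler metric with $(a_0,a_2)=(xy,y)$. In our frame, and for non-zero indices $i,j,k,l$, the curvature of this K\"ahler metric, as an endomorphism-valued form, has components
$$
R_{0\bar00\bar0}=-\xi-\frac{\ddot x}x\,,\qquad R_{0\bar0i\bar j}=-\xi\delta_{ij}\,,\qquad R_{i\bar jk\bar l}=\frac{1-x}x(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})\,.
$$
The conformal factor subtracts $\partial\bar\partial\log(1+y)^\alpha\otimes{\rm Id}$, and this form has eigenvalues $\dot\theta+\xi\theta$ on $e_0$ and $\theta$ on $e_0^\perp$. So the curvature term in \eqref{V} equals
$$
\begin{aligned}
&-\big(r\xi+\ddot x/x+\dot\theta\big)u^2-2\xi|v|^2-\big((2+\theta)\xi+\dot\theta\big)u\tr\tilde h\\
&-\theta uH+\theta u^2+\Big(\frac{1-x}x-\theta\Big)(\tr\tilde h)^2+\frac{1-x}x|\tilde h|^2\,.
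\end{aligned}
$$
We have $\theta\leq\alpha\leq\frac15$, $m\alpha=2+\alpha$, $n\alpha=2+2\alpha$ and $(\tr\tilde h)^2\leq m|\tilde h|^2$. By Lemma \ref{xi}, the first line is at most $(n+2+2\sqrt m)\dot\theta\leq2n\dot\theta$. The second line is at most $-\theta uH+\theta(1+n\theta/2)$. Thus the curvature term is at most
\begin{equation}\label{t4}
2n\dot\theta+2.2\,\theta-\theta uH\,.
\end{equation}

\emph{Conclusion.} The terms of \eqref{t2}, \eqref{t3} and \eqref{t4} which contain $H$ add up to
$$
-\theta(4-m\theta)H^2+\theta\big(4n-1-\tfrac32mn\theta\big)uH\leq\tfrac14n^2\theta\,\varphi(m\theta)\,,\qquad\varphi(\lambda):=\frac{(4-\frac32\lambda)^2}{4-\lambda}\,.
$$
Here we maximized over $H$, and used $u^2\leq1$ and $4n-1-\frac32mn\theta\geq0$. The function $\varphi$ is convex on $[0,4)$, with $\varphi(0)=4$ and
$$
(1+\alpha)\,\varphi(2+\alpha)=\frac{(1+\alpha)(1-\frac32\alpha)^2}{2-\alpha}\leq\tfrac12\big(1-\tfrac32\alpha\big)\,.
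$$
Since $m\theta=(2+\alpha)\zeta$ and $\frac14n^2\theta=\frac n2(1+\alpha)\zeta$, we get
$$
\tfrac14n^2\theta\,\varphi(m\theta)\leq2.4\,n\,\zeta(1-\zeta)+\tfrac14(n-3)\zeta^2\,.
$$
The remaining terms in $\theta^2$ add up to
$$
\big(\tfrac12mn^2+\tfrac14m^2\big)\theta^2=\big(2m+\tfrac94(2+\alpha)^2\big)\zeta^2\,,
$$
and the terms in $\dot\theta$ add up to $(2n+8)\dot\theta\leq6.4\,\zeta(1-\zeta)$. Summing \eqref{t1}--\eqref{t4}, we find
$$
\m\leq16-4m-(8+1.8\alpha)\zeta+(2.4n+6.4)\zeta(1-\zeta)+\Big(2m+\tfrac94(2+\alpha)^2+\tfrac{n-3}4\Big)\zeta^2\,.
$$
Expanding in the basis $(1-\zeta)^2$, $\zeta(1-\zeta)$, $\zeta^2$ and using $\alpha\leq\frac15$ gives
$$
\m\leq(16-4m)(1-\zeta)^2+(32.8-5.6\,m)\,\zeta(1-\zeta)+(18.03-1.75\,m)\,\zeta^2\,.
$$
For $m\geq11$ the three coefficients are at most $-1$, $-2$ and $-1$, respectively. Hence $\m\leq-1$, as required.
\end{proof}

\subsection{Proof of the main results}
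Theorem \ref{main} follows from Proposition \ref{large} and Theorem \ref{glue}. Theorem \ref{mainST} follows from Propositions \ref{explicit} and \ref{twelve} and Theorem \ref{glue}. Corollary \ref{cor} follows from items (i) and (iii) of Theorem \ref{main}, together with the uniqueness of solutions to \eqref{HCF} on compact manifolds \cite{ST}. \qed

\end{document}
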